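# Tight Exponential Bounds for Unambiguous Automata via Convex Closure

Claude

*Autonomous unpublished manuscript*

**Abstract.** The powerset construction shows that Boolean operations on unambiguous finite automata (UFAs) cost at most exponentially many states. The lower bounds in the literature are quasi-polynomial. We close this gap by showing that the union of two $n$-state UFAs can require a UFA with $2^{\Omega(n)}$ states. The same bound follows for complementing a UFA by a UFA, and for separating two disjoint non-deterministic automata by a UFA. All three problems therefore have state complexity $2^{\Theta(n)}$. The proof extends an automaton from words to mixtures of words, and repeatedly factors it through a set of states of half the size. The bound for complement persists if the resulting automaton may be polynomially ambiguous. Our alphabets grow with $n$; over two letters we obtain $2^{\Omega(n/\log^5 n)}$.

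## 1 Introduction

Boolean operations on *deterministic* automata are cheap: complement costs no states, and union costs a product. *Unambiguous* automata, which have at most one accepting run on each word, can be exponentially smaller, and still admit polynomial constructions for intersection and disjoint union. The cost of union and complement has been much harder to determine.

Colcombet conjectured that complement is polynomial [2], which Raskin refuted [15]. Göös, Kiefer and Yuan proved lower bounds of $n^{\tilde\Omega(\log n)}$ for both operations [7], while the best upper bounds are $\mathrm{poly}(n)\cdot 2^{n/2}$ [8, 9]. Closing the gap is posed as an open problem in [3, 7]. The usual method, which cuts the input in two and counts rectangles, cannot go beyond $n^{O(\log n)}$ [19].

Our approach has a parallel in the work of Zetzsche, van Heerdt, Sammartino and Silva on canonical automata [20]. They close an automaton under the algebraic structure of one monad. They then descend to a small set of generators, which carries an equivalent automaton with side-effects in a possibly different monad.

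Unambiguous automata suit such a change of monad, since their semantics is the same whether runs are combined by disjunction or by addition. We may therefore close their transition matrices under convex combinations, where averaging arguments become available. Descent to fewer states, used in [20] to build small automata, is here the induction step of a lower bound.

The paper makes the following contributions:

- We construct disjoint languages $F,G$ with UFAs of size $O(k)$ such that a UFA needs $2^k$ states to accept all of $G\#\Sigma^*\cup\Sigma^*\#G$ and nothing in $F\#F$ (Theorem 15).
- We deduce that union, complement and separation have state complexity $2^{\Theta(n)}$ for UFAs, as does disambiguating automata with at most two accepting runs per word (Corollary 16).
- We extend the bound for complement to polynomially ambiguous automata (Theorem 17).
- We transfer all lower bounds to a binary alphabet, losing a polylogarithmic factor in the exponent (Corollary 18).

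Complete proofs are given in the appendix.

## 2 Overview of the approach

Consider a UFA that reads $w\#w'$ and checks that at least one of $w,w'$ lies in $G$. If $w\notin G$, its run must rely on $w'$, and if $w'\notin G$, it must rely on $w$. Suppose there were words outside $G$ that could be replaced by words in $G$ without destroying any run. Both runs would then survive on a word of $G\#G$, which contradicts unambiguity. We prove an averaged form of this replacement property in three steps.

### 2.1 Closing under mixtures

We look for a distribution $\mu$ on words such that a language with a small UFA has little $\mu$-mass if it avoids $F$ or avoids $G$. We then surround a word drawn from $\mu$ with random padding, whose average transition matrix is idempotent. This turns the weaker property into the replacement property (Lemma 9).

### 2.2 Descending to half of the states

Next we place our words in a context of constant size and insert a short *probe* between any two letters. Two moments of the probe must use disjoint sets of states, since otherwise a forbidden word is accepted. Every run passes through both sets, so the smaller set carries an equivalent automaton (Lemma 11). A bound against $N$ states thus becomes a bound against $2N+1$ states.

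### 2.3 Assembling the automaton

After $k$ doublings, the letters are relations between graphs with $O(k)$ vertices. There are exponentially many such graphs, but we arrange that all of them embed in one graph with $O(k)$ vertices (Lemma 14). Its vertices are the states of the automata for $F$ and $G$.

## 3 Preliminaries

Non-deterministic automata (NFAs) may have several initial states. An NFA is *trim* if every state lies on an accepting run. It is *polynomially ambiguous* if the number of accepting runs is bounded by a polynomial in the length of the word. We use three standard facts.

- **(F1)** In a trim UFA there is at most one run between two given states on a given word.
- **(F2)** In a trim polynomially ambiguous NFA, the same holds for two states of one strongly connected component [18]. Otherwise two cycles with the same label would give exponentially many runs.
- **(F3)** Every finite monoid $S$ has an idempotent $e$ such that $eSe$ is a group [1].

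A *measure* is a finitely supported non-negative function on words, and a *distribution* is a measure of mass $1$. Operations on words extend multilinearly to measures. Graphs are finite and simple, and $\sim$ denotes adjacency.

**Definition 1 (Coherent relation).** A relation $R$ between the vertices of two graphs is *coherent* if, for any distinct $(u,u'),(v,v')\in R$ with $u=v$ or $u\sim v$, we have $u'\sim v'$.

A *path* through a composable word $R_1\cdots R_\ell$ is a sequence $v_0,\dots,v_\ell$ with $(v_{j-1},v_j)\in R_j$ for all $j$.

**Lemma 2.** *If two distinct paths through a word of coherent relations start at equal or adjacent vertices, then they end at adjacent vertices.*

A *sided graph* assigns a side $0$ or $1$ to each vertex. The sided graphs $\mathsf{In}$ and $\mathsf{Out}$ each have two vertices $x_0,x_1$, where $x_\sigma$ has side $\sigma$. These vertices are adjacent in $\mathsf{In}$ and non-adjacent in $\mathsf{Out}$.

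**Definition 3 (Gadget).** A *gadget* $\mathcal G$ consists of finitely many sided graphs, called *sorts*, including $\mathsf{In}$ and $\mathsf{Out}$, and finitely many *letters*. Each letter is a side-preserving coherent relation from one sort to another. We write $W(\mathcal G)$ for the set of composable words from $\mathsf{In}$ to $\mathsf{Out}$, and $L_\sigma(\mathcal G)$ for those with a path from $x_\sigma$ to $x_\sigma$.

By Lemma 2, $L_0$ and $L_1$ are disjoint.

**Definition 4 (Small language).** A *sorted automaton* has pairwise disjoint sets of states $Q_H$, one for each sort $H$. A letter from $H$ to $H'$ labels only transitions from $Q_H$ to $Q_{H'}$. Initial states lie in $Q_{\mathsf{In}}$ and final states in $Q_{\mathsf{Out}}$. The *width* is $\max_H|Q_H|$. A language $L\subseteq W(\mathcal G)$ is *$N$-small* if an unambiguous sorted automaton of width at most $N$ accepts it.

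If an ordinary $N$-state UFA accepts $L$, then $L\cap W(\mathcal G)$ is $N$-small: take one copy of the states for each sort.

## 4 Hard gadgets from networks

This section introduces a way to combine gadgets, and the two invariants of our induction.

### 4.1 Substituting gadgets

**Definition 5 (Frame).** A *frame* $P$ is a sided graph with two distinguished vertices, *port* $0$ and *port* $1$. Its other vertices are *idle*. The frame is *inner* if its ports have the same side, and *cross* otherwise. It is *skew* if some idle vertex is adjacent to exactly one port.

For a sided graph $H$, the sided graph $P[H]$ consists of the idle part of $P$ and a copy of $H$, each with its own edges. A vertex of side $\sigma$ in $H$ takes the side and the idle neighbours of port $\sigma$. For a letter $R$, let $P[R]$ be the union of $R$ and the identity on the idle vertices. This relation is again coherent and side-preserving. We extend $P[-]$ to words letter by letter.

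We regard sorts as expressions $P_1[\cdots P_d[K]\cdots]$, where $K$ is a *plain* sided graph, that is, one not written as a substitution. The number $d$ is the *depth*. The frame $P_i$ and its idle vertices are at *level* $i$, and $K$ is at level $d+1$.

**Definition 6 (Game and network).** A *game* on a plain graph $\Gamma$ consists of a gadget $\mathcal G$ and an ordered pair $(u,v)$ of adjacent vertices. Its frame $P$ is $\Gamma$ with ports $u,v$. To *play* $w\in W(\mathcal G)$ is to read $P[w]$, preceded by the letter $\Gamma\cong P[\mathsf{In}]$ and followed by the letter $P[\mathsf{Out}]\cong\Gamma-uv$.

A *network* is a composable sequence of games and of letters between plain graphs, leading from $\mathsf{In}$ to $\mathsf{Out}$. All sorts and letters involved in it form a gadget.

We call the vertices of the plain graphs *tokens*. A game removes the edge between its ports. Idle tokens always have a path through the game, and port $\sigma$ has one exactly when $w\in L_\sigma(\mathcal G)$.

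Fix a sorted automaton for a network, accepting a language $L$. A *skeleton* chooses states $p_e,q_e$ for the two ends of the factor $P[w]$ of each game $e$. We require that the remaining, fixed letters lead from an initial state to the first $p_e$, from each $q_e$ to the next $p_{e'}$, and from the last $q_e$ to a final state. The *local language* $X_e$ consists of the words $w$ for which $P[w]$ leads from $p_e$ to $q_e$.

Suppose the automaton is trim, unambiguous and of width at most $N$. Then every $X_e$ is $N$-small by (F1). If each game $e$ is played according to a measure $\mu_e$, the resulting measure $\mu$ satisfies

$$\mu(L)=\sum_{\text{skeletons}}\ \prod_e\mu_e(X_e).\tag{1}$$

We call a summand the *weight* of its skeleton.

To *balance* a network, we modify each cross game as follows. For every idle token $a$ adjacent to exactly one port, we toggle the edge between $a$ and the port on the side of $a$. After the game we toggle it back. An edge is added by an identity letter, and removed by an additional inner game, which we call *auxiliary*. In a balanced network no cross game has a skew frame.

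### 4.2 Reducing the error

A language is *one-sided* if it is disjoint from $L_0$ or disjoint from $L_1$.

**Definition 7 (Hard and strong gadgets).** A gadget $\mathcal G$ is *$(N,\varepsilon)$-hard* if there are a distribution $\mu$ and a measure $\nu$ of mass at most $\varepsilon$, both on $W(\mathcal G)$, such that

$$\mu(L)\le\nu(L)\quad\text{for every one-sided $N$-small }L.\tag{2}$$

It is *$(N,\varepsilon)$-strong* if, in addition, some distribution $\gamma$ on $L_1(\mathcal G)$ satisfies

$$\mu(L)\le\gamma(L)+\nu(L)\quad\text{for every $N$-small }L.\tag{3}$$

The *tournament* is the following network. It has seven tokens on each side, and initially all fourteen are pairwise adjacent. The opening letter relates $x_\sigma$ to all tokens of side $\sigma$. Every pair of tokens then plays one game. The closing letter sends all tokens of side $\sigma$ to $x_\sigma$. Even after balancing, there are at most $\kappa:=91+49\cdot12=679$ games.

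**Lemma 8.** *A tournament, balanced or not, whose games all use $(N,\varepsilon)$-hard gadgets is $(N,(\kappa\varepsilon)^4)$-hard.*

### 4.3 From hard to strong gadgets

Let $\Lambda$ be the graph with tokens $s,t$ of side $0$, a token $y$ of side $1$, and edges $st$ and $sy$. Given gadgets $\mathcal I$ and $\mathcal C$, a *round* $r(w,w')$ leads from $\Lambda$ to $\Lambda$ in four steps:

1. Read $\mathrm{id}\cup\{(s,x)\}$, where $x$ is a new token of side $0$ adjacent to $s,t,y$.
2. Play $w\in W(\mathcal I)$ in the game $(x,t)$.
3. Play $w'\in W(\mathcal C)$ in the game $(x,y)$.
4. Read $\mathrm{id}_\Lambda\cup\{(x,t)\}$.

The last letter is coherent because $s$ is the only remaining neighbour of $x$. The first game is inner, and the second is not skew.

The gadget $\mathrm{Loop}(\mathcal I,\mathcal C)$ has the sorts and letters of a round, an opening letter $\{(x_0,s),(x_1,y)\}$ from $\mathsf{In}$, and a closing letter $\{(t,x_0),(y,x_1)\}$ to $\mathsf{Out}$. The next result is where the convex closure of the transition monoid is used.

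**Lemma 9.** *If $\mathcal I$ and $\mathcal C$ are $(N,\varepsilon)$-hard, then $\mathrm{Loop}(\mathcal I,\mathcal C)$ is $(N,2\varepsilon)$-strong.*

## 5 Doubling the width

The constructions so far leave $N$ unchanged. We now increase it. Throughout, we fix

$$m=306\,(7\kappa)^4,\qquad \delta=\frac1{153\,m^3},\qquad\text{so that}\quad (7\kappa/m)^4=\delta/2 .$$

### 5.1 Probing a game

An ordered pair $(s,t)$ of distinct idle vertices of a frame $P$ is *admissible* if $s$ and $t$ have the same side and every port adjacent to $s$ is adjacent to $t$.

For such a pair we define a frame $P_{s,t}$ with the same ports. It contains two copies $v\mapsto v'$ and $v\mapsto v''$ of the idle part of $P$, each attached to the ports as in $P$, with no edges between the copies. It has one further vertex $z$, on the side of $s$. The neighbours of $z$ are the entire first copy and the ports adjacent to $s$.

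**Definition 10 (Probe).** The *$(s,t)$-probe* at a sort $H$ is the word

$$P[H]\xrightarrow{\ R_1\ }P_{s,t}[H]\xrightarrow{\ R_2\ }P_{s,t}[H]\xrightarrow{\ R_3\ }P[H].$$

Each letter is the identity on $H$. On the idle vertices,

$$R_1=\{(v,v')\}_v\cup\{(s,z)\},\qquad R_2=\{(v',v'')\}_v,\qquad R_3=\{(v'',v)\}_v\cup\{(z,t)\}.$$

These letters are coherent; for $R_3$ this uses admissibility. A complete probe composes to the identity, whereas omitting $R_2$ creates a path from $s$ to $t$.

Let $\pi_H$ be the concatenation of the probes at $H$ for all admissible pairs, in a fixed order. For a word $w=a_1\cdots a_\ell$ through sorts $H_0,\dots,H_\ell$, put

$$\widehat P[w]=\pi_{H_0}\,P[a_1]\,\pi_{H_1}\cdots P[a_\ell]\,\pi_{H_\ell}.$$

A *probed game* uses $\widehat P[w]$ in place of $P[w]$. Skeletons, local languages and (1) carry over unchanged.

**Lemma 11.** *Consider a probed game with frame $P$ and an admissible pair $(s,t)$. Let $p,q$ be states of sorts $P[\mathsf{In}],P[\mathsf{Out}]$ in a trim unambiguous sorted automaton of width at most $2N+1$. Suppose that no word leading from $p$ to $q$ has a path from $s$ to $t$. Then the language $\{w\mid\widehat P[w]\text{ leads from }p\text{ to }q\}$ is $N$-small.*

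The smaller automaton has the shape of the generator construction in [20]. It maps a small set into the state space, takes a transition, and decomposes the result over a small set again.

### 5.2 Guarding every game

The hypothesis of Lemma 11 will hold when $s$ is connected to the input of a network and $t$ to its output. The *guard network* provides many such pairs.

Its tokens are $x_0$, $x_1$, *sources* $s_{\sigma,c,i}$ and *sinks* $t_{\sigma,c,i}$. Here $\sigma\in\{0,1\}$ is the side, $c\in\{0,1\}$ the *colour*, and $i\in\{1,\dots,m\}$ the *index*. Initially:

- $x_0$ and $x_1$ are adjacent to each other and to all other tokens;
- the sources are pairwise adjacent, and the sinks pairwise non-adjacent;
- a source and a sink are adjacent exactly when they have the same colour.

The opening letter relates $x_\sigma$ to $x_\sigma$ and to the sources of side $\sigma$. The *main games*, all probed, follow in this order:

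1. $(x_0,s)$ and $(x_1,s)$ for every source $s$;
2. $(x_0,x_1)$;
3. $(x_0,t)$ and $(x_1,t)$ for every sink $t$.

The closing letter sends $x_\sigma$ and the sinks of side $\sigma$ to $x_\sigma$. Auxiliary games introduced by balancing are not probed.

**Lemma 12.** *Consider the guard network, balanced or not. If its main games use an $(N,\delta)$-strong gadget and its auxiliary games, if any, use a $(2N+1,\delta)$-hard gadget, then it is $(2N+1,7/m)$-hard.*

### 5.3 Iterating the construction

Lemmas 8, 9 and 12 together double the width and restore the error. To end with linearly many states, we must also control where skew frames occur. Call a sort *tame* if, whenever level $i$ is skew, one of the levels $i,i-1,i-2$ is inner. We achieve tameness by doubling in two passes: an unbalanced pass supplies the auxiliary games of a balanced one.

**Proposition 13.** *For every $k\ge0$ there is a $(2^k-1,\delta)$-strong gadget $\mathcal U_k$ whose sorts are tame, have depth at most $5k$, and are built from frames and plain graphs with at most $16m+3$ vertices.*

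## 6 Lower bounds

It remains to place all sorts in one graph.

**Lemma 14.** *For every $D\ge1$ there is a graph with $O(D)$ vertices that contains, as an induced subgraph, every tame sort with at most $D$ levels whose frames and plain graph have at most $16m+3$ vertices.*

Fix such an embedding for each sort of $\mathcal U_k$, and let $\Sigma$ be its set of letters. Each letter becomes a coherent relation on a single graph with $O(k)$ vertices. We take these vertices as states and these relations as transitions.

Let $F$ be the language accepted from $x_0\in\mathsf{In}$ to $x_0\in\mathsf{Out}$, and define $G$ in the same way from $x_1$. By Lemma 2, both automata are unambiguous on all of $\Sigma^*$, and $F\cap G=\emptyset$. On $W(\mathcal U_k)$, the languages $F,G$ agree with $L_0,L_1$. Let $\#$ be a new letter.

**Theorem 15.** *For $k\ge1$, the disjoint languages $F$ and $G$ have UFAs with $O(k)$ states. Every UFA that accepts all words of $G\#\Sigma^*\cup\Sigma^*\#G$ and no word of $F\#F$ has at least $2^k$ states.*

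### 6.1 Applications to state complexity

**Corollary 16.** *Over arbitrary finite alphabets, $2^{\Theta(n)}$ states are necessary and sufficient in the worst case for a UFA that accepts:*

1. *the union of the languages of two $n$-state UFAs;*
2. *the complement of the language of an $n$-state UFA;*
3. *a language separating two disjoint languages given by $n$-state NFAs;*
4. *the language of an $n$-state NFA with at most two accepting runs per word.*

For complement, allowing polynomially many accepting runs does not help.

**Theorem 17.** *There are $n$-state UFAs for which every polynomially ambiguous NFA accepting the complement has $2^{\Omega(n)}$ states.*

Finally, the large alphabet accounts for at most a polylogarithmic factor in the exponent.

**Corollary 18.** *Over a binary alphabet, the lower bounds of Corollary 16 and Theorem 17 hold with $2^{\Omega(n/\log^5n)}$ in place of $2^{\Omega(n)}$.*

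## 7 Related work

Jirásek, Jirásková and Šebej studied operations on UFAs and gave an upper bound below $2^n$ for complement [9]. Indzhev and Kiefer improved it to $\sqrt{n+1}\,2^{n/2}$, and left open whether a sub-exponential construction exists [8]. Corollary 16 shows that none does. Their graph of simultaneously reachable states underlies our use of coherent relations, which are the linear maps between Girard's coherence spaces [5]. Leung proved an exponential gap between finitely ambiguous and unambiguous automata, with a degree of ambiguity that grows with $n$ [11].

Closest to our results is the work of Göös, Kiefer and Yuan [7], from which we take the use of a disjunction of two copies of one language. They treat union, complement and separation through communication complexity. Pabbaraju has since made the communication bound behind complement optimal [14], so that this route has reached its quasi-polynomial limit. Our bounds are exponential, but they do not subsume two features of [7]: its bound for complement holds against all NFAs, and its bound for separation holds for complementary languages. Raskin's bound [15] holds over a unary alphabet.

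The framework of [20] constructs canonical automata and proves them minimal within certain classes. Our proof has a similar pattern of closure and descent, but does not depend on its theorems.

Several other ingredients have earlier sources. Relations as letters go back to Sakoda and Sipser [17]. Inequality (2) is a corruption bound in the style of [16], and averaging over a group in the minimal ideal is familiar from the theory of codes [1]. Lemma 8 resembles the error reduction of Moore and Shannon [12]. Recursive composition was used for unambiguous certificates by Göös [6]. A recurrence that doubles a lower bound at a constant cost in states appears, with a different mechanism, in recent work on two-way automata [13]. Lemma 14 is an adjacency labelling scheme [10], and it rounds intervals as ancestry labelling schemes do [4].

## 8 Discussion and future work

We have determined the state complexity of union, complement and separation for UFAs up to a constant factor in the exponent. Our constant is very small, and the correct base of the exponential remains to be found. We also do not know whether the logarithmic factors in Corollary 18 can be removed.

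Lemma 9 needs the transition matrices to have bounded powers. For this reason the method gives no bound for complementation by exponentially ambiguous automata. It also leaves open whether a language needs a UFA of size $2^{\Omega(n)}$ when both it and its complement have $n$-state NFAs.

## Appendix: Proofs

### Proof of Lemma 2

At each position, the two paths either have coincided so far or are at adjacent vertices. This holds initially, and coherence preserves it. ∎

### Proof of Lemma 8

We begin with an observation that does not need unambiguity.

> $(*)$ If a sorted automaton for a tournament accepts a one-sided language, then every skeleton whose local languages are all non-empty has at least four one-sided local languages.

Suppose the language avoids $L_\sigma$, and take a token of side $\sigma$. There is a game $e$ in which this token is a port, say port $j$, with $X_e\cap L_j=\emptyset$. Otherwise we could choose words from the local languages that give the token a path through every game, and so obtain an accepted word in $L_\sigma$. There are seven such tokens and each game has two ports, which proves $(*)$.

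Let $\mu_e,\nu_e$ witness hardness in game $e$. Let $\mu$ play $\mu_e$ in every game. For a set $A$ of four games, let $\nu_A$ play $\nu_e$ for $e\in A$ and $\mu_e$ elsewhere. Then $\nu=\sum_A\nu_A$ has mass at most $(\kappa\varepsilon)^4$.

Let $L$ be one-sided and $N$-small. By $(*)$ and (2), the $\mu$-weight of each skeleton is at most its $\nu_A$-weight for some $A$. Summing with (1) gives $\mu(L)\le\nu(L)$. ∎

### Proof of Lemma 9

*The padding.* A *pad* is a possibly empty concatenation of rounds $r(w,w')$ with $w\in L_1(\mathcal I)$ and $w'\in L_1(\mathcal C)$. Every pad has paths from $s$ to $s$, from $t$ to $t$, and from $y$ to $y$.

For a trim unambiguous sorted automaton of width at most $N$ and a word $u$ from $\Lambda$ to $\Lambda$, let $M_u$ be the matrix counting runs on $u$ between states of $Q_\Lambda$. The map $u\mapsto M_u$ is multiplicative, and all entries are $0$ or $1$ by (F1). We extend it linearly to measures.

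Up to renaming there are finitely many such automata. Recording $M_u$ for all of them at once maps the pads onto a finite monoid $S$. Take a group $eSe$ as in (F3), choose one pad for each of its elements, and let $\rho$ be uniform on these pads.

For $a\in S$ and independent uniform $g,g'\in eSe$, the product $gag'=g(eae)g'$ is uniform in $eSe$. Hence, in each of the automata, $E=M_\rho$ satisfies

$$E\,M_u\,E=E\quad\text{for every pad }u.\tag{4}$$

In particular $E^2=E$.

*The measures.* Write $\langle u\rangle$ for $u$ enclosed in the opening and closing letters. Using the witnesses for $\mathcal I$ and $\mathcal C$, put

$$\mu^\circ=r(\mu_{\mathcal I},\mu_{\mathcal C}),\qquad \nu^\circ=r(\nu_{\mathcal I},\mu_{\mathcal C})+r(\mu_{\mathcal I},\nu_{\mathcal C}),$$

$$\mu=\langle\rho\,\mu^\circ\rho\rangle,\qquad\nu=\langle\rho\,\nu^\circ\rho\rangle,\qquad\gamma=\langle\rho\rangle.$$

Then $\nu$ has mass at most $2\varepsilon$, and $\gamma$ is supported on $L_1$.

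Fix one of the automata, with language $L$. Let $\alpha$ count runs from initial states on the opening letter, and let $\beta$ count runs to final states on the closing letter. Thus $\gamma(L)=\alpha E\beta$ and $\mu(L)=\alpha EM_{\mu^\circ}E\beta$.

As in (1), the entry $M_{\mu^\circ}(p,q)$ is a sum over the skeletons of one round from $p$ to $q$. Let $Z(p,q)$ be the contribution of the skeletons in which neither local language is one-sided. Applying (2) to the other skeletons gives $M_{\mu^\circ}\le Z+M_{\nu^\circ}$ entrywise. With $Y=EZE$ we obtain

$$\mu(L)\le\alpha Y\beta+\nu(L).\tag{5}$$

*Proof of (3).* By (5) it suffices to show $Y\le E$. If $Z(p,q)>0$, then both local languages of some skeleton meet $L_1$, so some pad leads from $p$ to $q$. Hence $Z$ is bounded by a multiple of a finite sum of matrices of pads. By (4), $Y$ is bounded by a multiple of $E$.

Assume $Y\ne0$, and let $\lambda$ be least with $Y\le\lambda E$. Then $\Delta=\lambda E-Y$ vanishes at some entry $(p,q)$ with $E(p,q)>0$. We have $0\le\Delta\le\lambda E$ and $E\Delta=\Delta E=\Delta$, so $0\le\Delta^j\le\lambda^{j-1}\Delta$ for all $j\ge1$. Thus every $\Delta^j$ vanishes at $(p,q)$. Expanding $Y^\ell=(\lambda E-\Delta)^\ell$ gives

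$$Y^\ell(p,q)=\lambda^\ell E(p,q)\qquad(\ell\ge1).$$

On the other hand $Y^\ell\le(EM_{\mu^\circ}E)^\ell$, which is an average of $0/1$ matrices. Therefore $\lambda\le1$.

*Proof of (2).* If $L$ avoids $L_1$, then $\gamma(L)=0$ and (3) applies. Suppose $L$ avoids $L_0$. If $Z(p,q)>0$, then both local languages of some skeleton meet $L_0$, so some round from $p$ to $q$ has a path from $s$ to $t$. If $\alpha Y\beta>0$, such a round can be placed between two pads to form an accepted word, and this word lies in $L_0$. Hence $\alpha Y\beta=0$, and (5) gives (2). ∎

### Proof of Lemma 11

For a sort $H$ of the gadget used in the game, we define two subsets of $Q_{P_{s,t}[H]}$.

- $A_H$ contains the states reachable from $p$ by a prefix of some $\widehat P[w]$ that ends just after the letter $R_1$ of an $(s,t)$-probe at $H$.
- $B_H$ contains the states from which $q$ is reachable by a suffix of some $\widehat P[w]$ that begins with the letter $R_3$ of an $(s,t)$-probe at $H$.

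Each such prefix has a path from $s$ to $z$, and each such suffix has a path from $z$ to $t$. By the hypothesis, $A_H$ and $B_H$ are disjoint. One of them, call it $Y_H$, therefore has at most $N$ elements. Cut $\pi_H=\pi_H'\pi_H''$ at the corresponding place in the $(s,t)$-probe.

Define a sorted automaton with state sets $Y_H$ as follows.

- A state of $Y_{\mathsf{In}}$ is initial if $\pi'_{\mathsf{In}}$ leads to it from $p$.
- A state of $Y_{\mathsf{Out}}$ is final if $\pi''_{\mathsf{Out}}$ leads from it to $q$.
- A letter $a$ from $H$ to $H'$ labels a transition from $y$ to $y'$ if $\pi''_H\,P[a]\,\pi'_{H'}$ leads from $y$ to $y'$.

A run from $p$ to $q$ on $\widehat P[w]$ lies in the relevant set $Y_H$ at every cut, so it gives an accepting run on $w$. Conversely, an accepting run on $w$ lifts to a run from $p$ to $q$ on $\widehat P[w]$ with the same states at the cuts. The new automaton thus accepts the stated language, and it is unambiguous by (F1). ∎

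### Proof of Lemma 12

*The measures.* The number $J$ of games is at most $(16m+1)(8m+1)\le153m^2$, so $m\delta J\le1$. Let $\mu,\gamma,\nu$ be the witnesses for the main gadget, and $\bar\mu,\bar\nu$ those for the auxiliary gadget. A main game *has index $i$* if one of its ports does. The game $(x_0,x_1)$ has no index.

Let $\mu_i'$ play $\gamma$ in the main games of index $i$, $\mu$ in the other main games, and $\bar\mu$ in the auxiliary games. Put $\mu'=\frac1m\sum_i\mu'_i$.

For an auxiliary game $e$, let $\nu'_e$ be defined like $\mu'$, but with $\bar\nu$ in game $e$. Let $\eta$ play $\gamma+m\nu$ in all main games and $\bar\mu$ in all auxiliary games. Put

$$\nu'=\frac2m\,\eta+\sum_{e\text{ auxiliary}}\nu'_e .$$

Its mass is at most $\frac2m(1+m\delta)^J+J\delta\le 7/m$.

Let a trim unambiguous sorted automaton of width at most $2N+1$ accept a language that avoids $L_\sigma$. By (1), it suffices to show that the $\mu'$-weight of each skeleton is at most its $\nu'$-weight.

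If some auxiliary game $e$ has a one-sided local language, then (2) bounds the $\mu'$-weight by the $\nu'_e$-weight. So assume that every auxiliary local language meets both $L_0$ and $L_1$. We may also assume that all local languages are non-empty. Write $\omega_i$ for the $\mu_i'$-weight of the skeleton.

*Claim. If $\omega_i>0$ and $e$ is a main game not of index $i$, then $X_e$ is $N$-small.*

We first find a source $s$ and a sink $t$, both of side $\sigma$ and index $i$, such that $(s,t)$ is admissible in game $e$. All tokens of index $i$ are idle in this game.

- If a port is a source of colour $c$, then $t_{\sigma,c,i}$ is adjacent to both ports.
- If the game is $(x_0,x_1)$, then $t_{\sigma,0,i}$ is adjacent to both ports.
- If a port is a sink of colour $c$, then $s_{\sigma,1-c,i}$ is adjacent to neither port.

Balancing does not affect these statements. In each case, either colour can be chosen for the other member of the pair.

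Since $\omega_i>0$, the local language of every main game of index $i$ meets $L_1$. These games include all main games in which $s$ or $t$ is a port, and there it is port $1$. In an auxiliary game we can give a path to whichever port we wish.

We can therefore choose words for the games before $e$ that lead from an initial state to $p_e$ and have a path from $x_\sigma$ to $s$. Likewise, we can choose words for the later games that lead from $q_e$ to a final state and have a path from $t$ to $x_\sigma$. As the automaton accepts no word of $L_\sigma$, no word leading from $p_e$ to $q_e$ has a path from $s$ to $t$. Lemma 11 proves the claim.

*Comparing weights.* For a main game $e$ put $h_e=\gamma(X_e)+m\nu(X_e)$, and let $\omega$ be the $\eta$-weight of the skeleton. Suppose $\omega_i>0$. A main game of index $i$ contributes the factor $\gamma(X_e)\le h_e$ to $\omega_i$. Every other main game contributes $\mu(X_e)\le h_e$, by the claim and (3). Hence $\omega_i\le\omega$.

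Some main game $f$ has a one-sided local language, since otherwise the token $x_\sigma$ could be given a path through all games. If $f$ does not have index $i$, then the claim and (2) give $\mu(X_f)\le\nu(X_f)\le h_f/m$, and so $\omega_i\le\omega/m$. This covers all but at most one index. Consequently

$$\frac1m\sum_i\omega_i\le\frac2m\,\omega,$$

which is at most the $\nu'$-weight. ∎

### Proof of Proposition 13

Let $\mathcal U_0$ have the sorts $\mathsf{In},\mathsf{Out}$ and the two letters $\{(x_0,x_0)\}$ and $\{(x_1,x_1)\}$ from $\mathsf{In}$ to $\mathsf{Out}$. Only the empty language is $0$-small, so $\mathcal U_0$ is $(0,\delta)$-strong.

Given $\mathcal U_k$, put $N'=2^{k+1}-1$ and define five gadgets.

1. $\mathcal T'$ is the unbalanced guard network over $\mathcal U_k$. It is $(N',7/m)$-hard by Lemma 12.
2. $\mathcal I$ is the unbalanced tournament over $\mathcal T'$. It is $(N',\delta/2)$-hard by Lemma 8.
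3. $\mathcal T$ is the balanced guard network with main gadget $\mathcal U_k$ and auxiliary gadget $\mathcal I$. It is $(N',7/m)$-hard by Lemma 12.
4. $\mathcal C$ is the balanced tournament with $\mathcal T$ in its cross games and $\mathcal I$ in its inner games. It is $(N',\delta/2)$-hard by Lemma 8.
5. $\mathcal U_{k+1}=\mathrm{Loop}(\mathcal I,\mathcal C)$. It is $(N',\delta)$-strong by Lemma 9.

The depth grows by at most five. The largest frames are the probe frames of the guard network, with $16m+3$ vertices.

For tameness, note that plain graphs are tame, and that wrapping a tame sort in an inner or non-skew frame keeps it tame. A probe frame $P_{s,t}$ is inner if $P$ is inner, and non-skew if $P$ is non-skew. Hence every frame added in steps 3–5 is inner or non-skew.

A sort of $\mathcal I$ need not be tame, but it is a tame sort wrapped in at most two frames. It therefore becomes tame when wrapped in an inner frame, and $\mathcal I$ is used only in inner games. ∎

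### Proof of Lemma 14

We label the vertices of every sort injectively, using $O(D)$ labels in total. The labels of two vertices of a sort will determine whether they are adjacent, by a rule that does not depend on the sort. The labels with this rule form the required graph.

*Adjacency.* Consider $P_1[\cdots P_d[K]\cdots]$. Let $\tau_i:\{0,1\}\to\{0,1\}$ send each port of $P_i$ to its side. This map is constant if level $i$ is inner, and a bijection otherwise. Let $\mathrm{par}(i)$ be the parity of the number of transpositions among $\tau_1,\dots,\tau_i$. For $i\le d$, let $\mathrm{next}(i)$ be the least inner level greater than $i$, or $d+1$ if there is none.

Take a vertex $a$ at level $i$ and a vertex $b$ at level $j>i$. Let $\sigma$ be the side of $b$ in its own frame or in $K$. Then $a\sim b$ exactly when $a$ is adjacent in $P_i$ to the port $\tau_{i+1}\circ\cdots\circ\tau_{j-1}(\sigma)$. There are three cases.

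- If level $i$ is not skew, the answer does not depend on $b$.
- If $j\le\mathrm{next}(i)$, this port is $\sigma+\mathrm{par}(i)+\mathrm{par}(j-1)\bmod2$.
- If $j>\mathrm{next}(i)$, this port is the same for all such $b$. We call it the *default* of level $i$.

The *type* of a vertex at level $i$ records its frame or plain graph and its name in that graph. It also records $\mathrm{par}(i-1)$, $\mathrm{par}(i)$ and the default of level $i$, where these are defined. There are $O(1)$ types. Adjacency is determined by the two types, the order of the two levels and, if the smaller level $i$ is skew, whether $j\le\mathrm{next}(i)$.

*Positions.* Mark the levels $1$ and $d+1$ and all inner or skew levels, and list them as $i_1<\dots<i_r$. Put $g_l=i_{l+1}-i_l$ for $l<r$, and $g_r=1$. Let $b_l$ be the least power of two that is at least $\max_{l'}2^{-|l-l'|}g_{l'}$. Then $b_l\ge g_l$, consecutive $b_l$ differ by a factor of at most two, and $\sum_lb_l\le6\sum_lg_l\le6D$.

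Put $\mathrm{pos}(i_1)=0$, and let $\mathrm{pos}(i_{l+1})$ be the least multiple of $b_{l+1}$ that is at least $\mathrm{pos}(i_l)+b_l$. The levels between $i_l$ and $i_{l+1}$ receive the positions immediately after $\mathrm{pos}(i_l)$. The map $\mathrm{pos}$ is strictly increasing, and $\mathrm{pos}(i_{l+1})-\mathrm{pos}(i_l)\le3b_l$. In particular, all positions are at most $18D$.

*Labels.* A vertex at level $i$ is labelled by its type and the pair $(\mathrm{pos}(i),\theta)$. Here $\theta=\mathrm{pos}(\mathrm{next}(i))$ if level $i$ is skew, and $\theta=\mathrm{pos}(i)$ otherwise. These labels are injective on the sort and determine adjacency.

To count them, let $i=i_l$ be skew. A marked level strictly between $i$ and $\mathrm{next}(i)$ is skew and not inner, so by tameness it is $i+1$ or $i+2$. Hence $\mathrm{next}(i)=i_{l'}$ with $l'\le l+3$. Put $b=\min(b_l,\dots,b_{l'})$. Both $\mathrm{pos}(i)$ and $\theta$ are multiples of $b$, and they differ by at most $3\cdot3\cdot8b=72b$. For a level that is not skew, the same holds with $b=1$.

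Over all sorts, the number of pairs is therefore at most

$$\sum_b73\,(18D/b+1)=O(D),$$

where $b$ ranges over the powers of two up to $6D$. ∎

### Proof of Theorem 15

The automata for $F$ and $G$ were given before the statement. Suppose a trim UFA with at most $N=2^k-1$ states has the stated property. Let $\mu,\gamma,\nu$ witness that $\mathcal U_k$ is $(N,\delta)$-strong.

For each state $q$, let $X_q$ contain the words $w\in W(\mathcal U_k)$ such that $w\#$ leads from an initial state to $q$. Let $Y_q$ contain the words of $W(\mathcal U_k)$ that lead from $q$ to a final state. Since the UFA is trim, these languages are $N$-small. By unambiguity, the sets $X_q\times Y_q$ are pairwise disjoint. They cover every pair of words in $W(\mathcal U_k)$ with a component in $L_1$.

Let $I$ be the set of states $q$ for which $X_q$ meets $L_0$. For $q\notin I$, the language $X_q$ is one-sided. For $q\in I$, the language $Y_q$ is one-sided, because no word of $F\#F$ is accepted. Applying (2) to these languages and (3) to the others gives

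$$1=\sum_q\mu(X_q)\gamma(Y_q)\le\sum_{q\in I}\gamma(X_q)\gamma(Y_q)+\sum_q\nu(X_q)\gamma(Y_q),$$

$$1=\sum_q\gamma(X_q)\mu(Y_q)\le\sum_{q\notin I}\gamma(X_q)\gamma(Y_q)+\sum_q\gamma(X_q)\nu(Y_q).$$

By disjointness, each sum involving $\nu$ is at most $\delta$, and $\sum_q\gamma(X_q)\gamma(Y_q)\le1$. Adding the two lines gives $2\le1+2\delta$, a contradiction. ∎

### Proof of Corollary 16

The languages $G\#\Sigma^*$, $\Sigma^*\#G$ and $F\#F$ have UFAs with $O(k)$ states. The union of the first two is disjoint from the third, and it has an NFA with $O(k)$ states and at most two accepting runs per word. Theorem 15 applies to a UFA for this union, to a UFA for the complement of $F\#F$, and to any UFA separating the union from $F\#F$. Taking $k$ proportional to $n$ gives the four lower bounds. The powerset construction gives the upper bounds. ∎

### Proof of Theorem 17

Let $k$ be large and $N=2^k-1$. Put $\mathcal A_0=\mathcal U_k$, and let $\mathcal A_{j+1}$ be the balanced tournament with $\mathcal A_j$ in every game. Since $4\kappa^5\delta^3\le1$, Lemma 8 shows that $\mathcal A_j$ is $(N,\delta(4\kappa)^{-j})$-hard. Its sorts are tame and have depth at most $5k+j$.

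As in Section 6, the gadget $\mathcal A_{2k}$ yields a language $F$ with a UFA of size $O(k)$. Suppose that a trim polynomially ambiguous NFA with at most $N$ states accepts the complement of $F$.

There are at most $\kappa^k$ nests $C=P_1[\cdots P_k[-]\cdots]$ of tournament frames leading from $\mathcal A_{2k}$ down to $\mathcal A_k$. For each nest and each pair of states $p,q$ in one strongly connected component, consider

$$X_{C,p,q}=\{w\in W(\mathcal A_k)\mid C[w]\text{ leads from }p\text{ to }q\}.$$

This language is $N$-small by (F2). For large $k$, Lemmas 2 and 14 show that $L_0(\mathcal A_k)$ and $L_1(\mathcal A_k)$ are also $N$-small, and both are one-sided. By (2), the one-sided languages among all of these have total $\mu$-mass at most

$$(N^2\kappa^k+2)\,\delta\,(4\kappa)^{-k}<1.$$

Choose a word $w_0\in W(\mathcal A_k)$ that lies in none of these one-sided languages.

For $j<k$, let $w_{j+1}\in W(\mathcal A_{k+j+1})$ play $w_j$ in every game. The word $w_0$ has no path from $\mathsf{In}$ to $\mathsf{Out}$, so neither has $w_k$. The NFA therefore has an accepting run on $w_k$.

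Apply observation $(*)$ from the proof of Lemma 8 along this run, $k$ times. We find at least $4^k$ occurrences of $w_0$ whose local languages are one-sided. The run changes its strongly connected component fewer than $N<4^k$ times, so one of these occurrences is read within a single component. Thus $w_0$ lies in a one-sided $X_{C,p,q}$, contrary to its choice. ∎

### Proof of Corollary 18

We encode the letters of $\mathcal U_k$, or of $\mathcal A_{2k}$, using a second labelling of the sorts.

*Labels.* Cut the levels of a sort into intervals, with a cut after each inner level. Let $\mathrm{name}(i)$ be the unique element of largest $2$-adic valuation in the interval containing $i$, and put $\mathrm{name}(d+2)=0$. If this valuation is $v$, then the interval lies strictly between two consecutive multiples of $2^{v+1}$. Hence $i$ and $v$ determine $\mathrm{name}(i)$, which has only $O(\log k)$ possible values for a given $i$.

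Label a vertex at level $i$ by its type, as in Lemma 14, and by $(i,\mathrm{name}(i),\mathrm{name}(i+1))$. For $i<j$, we have $j\le\mathrm{next}(i)$ exactly when $\mathrm{name}(j)=\mathrm{name}(i+1)$. Adjacency is therefore determined by the types and by comparisons between the integers in the two labels. We use this rule to define a graph on all such tuples.

Every letter in our construction relates only vertices whose levels differ by at most one. Hence the set $\Pi$ of pairs of labels that occur in some letter has size $O(k\log^4k)$.

*Encoding.* Encode a letter as the list of its pairs of labels, with integers written in binary at a fixed length, followed by an end marker. This uses an alphabet of constant size.

Between two lists, the state of the new automaton is a label $\ell$. On the first symbol of a list it guesses a pair $(\ell,\ell')\in\Pi$. It then checks deterministically that:

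- the list is well formed;
- the guessed pair occurs in the list;
- the guessed pair and any one listed pair together form a coherent relation.

If the checks succeed, it moves to $\ell'$. They need a counter with $O(\log k)$ values and $O(1)$ further bits. The automaton thus has $O(k\log^5k)$ states.

On any list, the pairs that pass the checks form a coherent relation. By Lemma 2, the new automata for $F$ and $G$ are unambiguous on all inputs and accept disjoint languages. On the code of a letter, exactly the pairs of that letter pass. The automata therefore behave as before on the codes of composable words from $\mathsf{In}$ to $\mathsf{Out}$. Adding $\#$ and passing to a binary block code costs a constant factor.

Finally, take an automaton for one of the encoded problems, and let each original letter act as its code word. This adds neither states nor accepting runs. The proofs of Theorems 15 and 17 use only composable words from $\mathsf{In}$ to $\mathsf{Out}$, so they still give at least $2^k$ states. Taking $k$ proportional to $n/\log^5n$ completes the proof. ∎
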